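# Triangle decompositions of sparse random graphs: entrywise corrections and random covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yuster conjectured in 2007 that a random graph can be packed almost perfectly with triangles once its density exceeds about $(\log n/n)^{1/2}$. The best previous result requires density $n^{-1/3+\beta}$ with $\beta>0$. We prove the conjecture, and its counterpart for random regular graphs, up to a power of $\log n$ in the density. In this range we also find the triangle packing number exactly. The proof has two parts: (i) a signal-plus-noise series expansion that corrects triangle weights entrywise, and (ii) an absorber built from random covers of a triangulated surface.

## 1. Introduction

Let $G\sim G(n,p)$ be a binomial random graph. A *packing* is a set of edge-disjoint triangles, and its *leave* is the graph of uncovered edges. A *triangle decomposition* is a packing with empty leave. A graph that has one is *divisible*: its degrees are even and its number of edges is a multiple of three.

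**Question 1.** How small can $p$ be if divisibility is to be the only obstacle to a triangle decomposition?

At $p=n^{-1/2}$ a positive fraction of the edges lie in no triangle. We show that $p=n^{-1/2}(\log n)^C$ suffices. Theorems 2 and 3 give an approximate decomposition, Theorems 4 and 5 make it exact, and Theorem 6 treats binomial and regular random graphs.

Yuster (2007) made two conjectures, which we state as in Delcourt et al. (2024). The first is that $G(n,p)$ has a packing leaving at most $3n$ edges when $p\ge(1+\varepsilon)(\log n/n)^{1/2}$. The second is that a divisible random $r$-regular graph has a triangle decomposition when $r\gg(n\log n)^{1/2}$. Keevash (2014) covers $r\ge n^{1-\varepsilon}$ for a small $\varepsilon$. To our knowledge the best bounds are those of Delcourt et al. (2024): a leave of $n+O(1)$ edges for $p\ge n^{-1/3+\beta}$, and a decomposition for $r\ge n^{2/3+\beta}$. Later work concerns the fractional relaxation. Following Mahabaduge & Simkin (2025) and Joos & Smith (2026), Tran (2026) found its threshold up to a constant factor.

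Our starting point is the method of Cape et al. (2019). They write a matrix as signal plus noise, expand its eigenvectors in powers of the noise, and extract entrywise bounds from the series. We apply this method to the inverse Gram matrix of the edge–triangle incidence matrix. As a result, an arbitrary part of a sparse random slice of $G$ can be set aside, and the rest packed with a leave far sparser than that slice.

The part set aside is an absorber. The density of bounded-size absorbers is what limits Delcourt et al. (2024) to the exponent $1/3$. We use surfaces with more than $n^{3/2}$ faces instead. There are enough such surfaces for them to appear near density $n^{-1/2}$.

We do not obtain the conjectured power of the logarithm, and we do not treat larger cliques.

## 2. Preliminaries

Graphs are simple and have vertex set $[n]$ unless stated otherwise. We write $e(L)$ and $\Delta(L)$ for the number of edges and the maximum degree of $L$. For a set $P$ of triangles, $\partial P$ is the graph formed by their edges. The *codegree* of two vertices is their number of common neighbours. A *fractional decomposition* assigns nonnegative weights to triangles so that each edge has total weight one.

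The symbol $\|\cdot\|_t$ denotes the $\ell_t$ norm and the induced operator norm. By interpolation, a symmetric matrix satisfies $\|M\|_t\le\|M\|_\infty$. Throughout, $n$ is large, implied constants are absolute, and "with high probability" means with probability tending to one.

A random subset $B$ of a finite set $X$ is *$\kappa$-spread* if $\mathbb P(T\subseteq B)\le\kappa^{|T|}$ for all $T\subseteq X$. The set $X_\pi$ contains each element of $X$ independently with probability $\pi$. Besides the Chernoff and matrix Bernstein inequalities, we use four published results.

**Fact A** (Frankston et al., 2021). There is a constant $K_0\ge1$ such that, if $B$ is $\kappa$-spread, $|X|\ge2$ and $\pi_0=K_0\kappa\log|X|\le1$, then $X_{\pi_0}$ contains a possible value of $B$ with probability at least $1/2$.

**Fact B** (Ehard et al., 2020, a special case of Theorem 1.2). There is $\eta_0\in(0,1/3)$ such that the following holds for large $\Delta$. Consider a 3-uniform hypergraph with maximum degree at most $\Delta$ and at most $\exp(\Delta^{\eta_0})$ hyperedges, any two of which share at most one vertex. Take at most $\exp(\Delta^{\eta_0})$ sets $F$ of hyperedges, each of size at least $\Delta^{3/2}$. Then some matching contains at least $(1-\Delta^{-\eta_0})|F|/\Delta$ members of every $F$.

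**Fact C** (Liebeck & Shalev, 2004, Theorem 1.1). The sum of $1/\chi(1)$ over the irreducible characters $\chi$ of $S_m$, other than the trivial and sign characters, tends to zero as $m\to\infty$.

**Fact D.** Let $n^{1/2}\log n\le r=o(n)$. A uniformly random $r$-regular graph can be coupled to contain $G(n,p)$ with high probability, for some $p=(1-o(1))r/n$ (Dudek et al., 2017). With high probability all its codegrees are $(1+o(1))r^2/n$ (Krivelevich et al., 2001).

## 3. Main results

### 3.1. Setting

Let $G\sim G(n,p)$ and $d=np^2$.

**Assumption 1.** The density satisfies $n^{-1/2}(\log n)^C\le p\le1$, where $C$ is a sufficiently large absolute constant.

**Assumption 2.** The graph $H$ contains $G$, and all its codegrees are at most $(1+\varepsilon)d$.

The graph $H$ may depend on $G$ in any way. This matters because we cannot control where the absorber lies.

### 3.2. Approximate decomposition (entrywise corrections)

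The first result is deterministic. It turns a spectral bound on the noise into an entrywise bound that does not depend on the dimension.

**Theorem 2.** *There is $\varepsilon_0>0$ with the following property. Let $Q$ be a zero-one matrix with three ones in each column and at most $2d$ ones in each row. Suppose that*
$$d^{-1}QQ^\top=M+E,\qquad \|M\|_\infty\le5,\qquad\|M^{-1}\|_\infty\le5,\qquad \|E\|_2\le\varepsilon_0,$$
*with $M$ symmetric. Then for every $b$ there is $x$ with $Qx=b$ and $\|x\|_\infty\le1800\|b\|_\infty/d$.*

**Theorem 3.** *Let $\eta=\eta_0/2$. Under Assumption 1, with high probability every $H$ satisfying Assumption 2 with $\varepsilon=10^{-4}$ has a fractional decomposition with weights at most $2/d$, and a packing whose leave has maximum degree at most $np\,d^{-\eta}$.*

**Remark 1.** Cape et al. (2019) control their series by an entrywise concentration assumption on powers of $E$ applied to fixed vectors. Here $b$ depends on $E$. We therefore sum the series in $\ell_t$, then pass to $t=1$ by a change of variables like the one in Matoušek (1997). Dukes (2012) studied fractional decompositions of dense graphs by perturbing the same linear system.

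### 3.3. Exact decomposition (random covers)

Call a graph $A$ a *$D$-absorber* if $A\cup L$ has a triangle decomposition for every divisible $L$ that is edge-disjoint from $A$ and has $\Delta(L)\le D$. Taking $L$ empty shows that $A$ is divisible.

**Theorem 4.** *There is a constant $c_1$ such that, if $D\ge n^{1/2}$ and $D(\log n)^{c_1}/n\le p\le1$, then with high probability $G(n,p)$ contains a $D$-absorber.*

**Theorem 5.** *Under Assumption 1, with high probability every divisible $H$ satisfying Assumption 2 with $\varepsilon=10^{-5}$ has a triangle decomposition.*

**Remark 2.** The outline of reserving an absorber, restoring regularity and packing the rest follows Glock et al. (2023) and Delcourt et al. (2024). Sah et al. (2023) combined absorption with spread measures. The link between designs and two-coloured surfaces is classical (Grannell & Griggs, 2007), as is the Frobenius–Mednykh method of counting covers by characters. Magee & Puder (2023) study local statistics of random covers of a fixed surface. The new steps are a spread estimate for covers that holds for sets of every size, and its conversion into one absorber for all $L$.

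### 3.4. Binomial and regular random graphs

Let $\mathrm{odd}(G)$ be the number of vertices of odd degree. Every leave has at least $\mathrm{odd}(G)/2$ edges.

**Theorem 6.** *There is a constant $C$ for which the following hold.*

*(i) If $n^{-1/2}(\log n)^C\le p\le1/2$, then with high probability the largest packing of $G\sim G(n,p)$ has exactly*
$$\left\lfloor\frac{e(G)-\mathrm{odd}(G)/2}{3}\right\rfloor$$
*triangles and leaves $(1/4+o(1))n$ edges.*

*(ii) If $n^{1/2}(\log n)^C\le r=o(n)$, $r$ is even and $3\mid rn$, then with high probability a uniformly random $r$-regular graph has a triangle decomposition.*

Larger values of $r$ are covered by Delcourt et al. (2024).

## Supplementary material

### S1. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* For real $y_i$ put $z_i=\operatorname{sgn}(y_i)|y_i|^{1/t}$. By homogeneity and compactness, there is an absolute $t\in(1,2)$ such that
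$$|z_1+z_2+z_3|^t\le|y_1+y_2+y_3|+\frac{|y_1|+|y_2|+|y_3|}{3600}\qquad(y\in\mathbb R^3).\tag{1}$$

The row sums of $M+E$ are at most 6, so $\|E\|_1\le11$. The Riesz–Thorin theorem gives $\|E\|_t\le11^{2/t-1}\varepsilon_0^{2-2/t}$, which is at most $1/10$ for small $\varepsilon_0$. Hence the series
$$(M+E)^{-1}=\sum_{j\ge0}(-M^{-1}E)^jM^{-1}$$
converges on $\ell_t$ and has norm at most 10. Interpolation also gives $\|Q\|_t\le3d^{1-1/t}$. Therefore $\|z\|_t\le30d^{-1/t}\|Q^\top z\|_t$ for every $z$, and so
$$d\|z\|_t^t\le900\|Q^\top z\|_t^t.$$

Given $y$, define $z$ as above and sum (1) over the columns of $Q$. This yields
$$d\|y\|_1\le900\|Q^\top y\|_1+d\|y\|_1/2.$$
Thus $Q^\top y\mapsto\langle b,y\rangle$ is a well-defined functional on a subspace of $\ell_1$, with norm at most $1800\|b\|_\infty/d$. Its Hahn–Banach extension is the required $x$. ∎

*Proof of Theorem 3.* With high probability $G$ has degrees $(1+o(1))np$ and codegrees $(1+o(1))d$. Let $Q$ be its edge–triangle incidence matrix and $N$ its vertex–edge incidence matrix. Take as signal
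$$M=I+(np)^{-1}N^\top N,\qquad M^{-1}=I-N^\top(npI+NN^\top)^{-1}N.$$
The matrix $npI+NN^\top$ is diagonally dominant with margin $np$, so its inverse has $\ell_\infty$ norm at most $1/(np)$. It follows that $\|M\|_\infty,\|M^{-1}\|_\infty\le5$.

Let $A_v$ be the adjacency matrix of the graph induced on the neighbourhood of $v$, indexed by the edges at $v$. Let $J_v$ be the all-ones matrix on these edges, and let $d_e$ count the triangles on $e$. Then
$$dE=\operatorname{diag}(d_e-d)+\sum_v(A_v-pJ_v).$$
Conditionally on the neighbourhood of $v$, the matrix Bernstein inequality gives $\|A_v-pJ_v\|_2=O\{(d\log n)^{1/2}\}$ with probability at least $1-n^{-2}$. Each edge lies in two blocks, so $\|E\|_2=o(1)$. Theorem 2 therefore applies.

Now take $H$. Each edge of $H\setminus G$ spreads weight one equally over its triangles whose other two edges lie in $G$. These weights are at most $2/d$. An edge $e$ of $G$ lies in at most $2\varepsilon d$ such triangles, so it receives a load $\ell_e\le4\varepsilon$.

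Put $b_e=1-\ell_e-d_e/d$. Then $\|b\|_\infty\le5\varepsilon$, and Theorem 2 gives $x$ with $Qx=b$ and $\|x\|_\infty\le1/d$. Giving each triangle $\tau$ of $G$ weight $1/d+x_\tau$ completes the fractional decomposition.

Keep each triangle independently with probability $d/2$ times its weight. In some outcome every edge of $H$ lies in $(1\pm d^{-1/3})d/2$ kept triangles. Regard these as hyperedges on the edge set of $H$. Apply Fact B with $\Delta=(1+d^{-1/3})d/2$ to the sets $F_v$ of kept triangles at each vertex $v$, which have size at least $d^2/5$. The resulting packing covers all but an $O(d^{-\eta_0})$ fraction of the edges at every vertex. Finally, counting paths of length two from a vertex and using Assumption 2 gives $\Delta(H)\le2np$. ∎

### S2. A spread absorber for one graph

Put $g=\lceil\log n\rceil$ and fix a prime $k\in[11g,22g]$. Suppose $n^{1/2}\le D\le n/k^7$. Fix an odd integer $m\in[Dn,Dn+2]$ and put $\Lambda=2k^5D$. Call $L$ *admissible* if it is divisible, $e(L)\le Dn$ and $\Delta(L)\le k^5D$.

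**Proposition 7.** *There is a constant $c_0\ge1$ such that every admissible $L$ has a random packing $B$ in the complete graph, edge-disjoint from $L$, with two properties.*

*(a) $B$ is $\kappa$-spread, where $\kappa=k^{c_0}D/n^2$.*

*(b) For every value of $B$ and every $B'\subseteq B$, there are $B''\subseteq B\setminus B'$ and a packing of $L\cup\partial B''$ whose leave $L'$ satisfies*
$$e(L')\le72k|B'|,\qquad\Delta(L')\le\Delta(L)+27k^3D.$$

*Proof.* **Step 1: padding.** Add $m-e(L)/3$ triangles to $L$ one at a time, each uniform among the triangles edge-disjoint from the current graph. Call the added packing $B_1$ and the resulting graph $L^+$. It has $3m$ edges and even degrees.

Only $o(n^3)$ triangles are ever blocked, so a step picks a given triangle with probability at most $7/n^3$. With high probability, therefore, no degree grows by more than $10D$.

If no current edge leaves a set of $s\le n/2$ vertices, the next triangle crosses that cut with probability at least $s/(2n)$. A union bound over cuts shows that $L^+$ is connected with high probability.

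Condition on both events. Then $B_1$ is $14m/n^3$-spread. Fix $B_1$ and an Euler tour of $L^+$.

**Step 2: the base surface.** Let $K$ have vertices $(j,a,c)\in\mathbb Z_3\times\mathbb Z_k\times\mathbb Z_k$ and oriented edges
$$(j,a,c)\longrightarrow(j+1,\ a',\ c+a^2-a+2aa'),\qquad a'\in\mathbb Z_k.$$
It has $3k^2$ vertices and $3k^3$ edges, and each vertex has $k$ in-edges and $k$ out-edges.

Going once round the classes $j$ with second coordinates $(a_0,a_1,a_2)$ changes $c$ by $\Sigma(\Sigma-1)$, where $\Sigma=a_0+a_1+a_2$. Since $k$ is prime, the triangles of $K$ are those with $\Sigma=0$, called *black*, and those with $\Sigma=1$, called *white*. Each edge lies in exactly two triangles, one of each colour. The triangles at a vertex form a single alternating cycle of length $2k$.

Let $o$ be the black triangle on the vertices $(j,0,0)$. Any other black triangle has at most one vertex in $o$.

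The *height* of a triangle is $a_0-a_1$. Each height has $k^2$ triangles of each colour, and every vertex lies in a black triangle of every height. Fix $g$ disjoint *bands*, each consisting of ten consecutive nonzero heights.

Given a band, call an edge *hidden* if its black triangle has height in the band. Call a triangle hidden if it has a hidden edge. All other edges and triangles are *visible*. A white triangle of height $h$ borders black triangles of heights $h-1$, $h$ and $h+1$. So there are $30k^2$ hidden edges and $22k^2$ hidden triangles.

The hidden triangles are connected through hidden edges. To see this, let $\mathbf e_0,\mathbf e_1,\mathbf e_2$ be the unit vectors of $\mathbb Z_k^3$. Crossing a white triangle moves the coordinates $(a_0,a_1,a_2)$ of a black triangle by any chosen $\mathbf e_i-\mathbf e_j$. The moves $\mathbf e_0-\mathbf e_2$ and $\mathbf e_2-\mathbf e_1$ each raise the height by one, and their difference is $(1,1,-2)$. Hence all coordinate triples in the band can be reached. If $u$ has coordinate sum $-1$, the circuit through $u+\mathbf e_2$, $u+\mathbf e_0$, $u+\mathbf e_1$ changes $c$ by 2. Such a circuit fits in the band, so all values of $c$ can be reached too.

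**Step 3: the random cover.** Assign a permutation $\sigma_e\in S_m$ to each edge $e=xy$ of $K$. This defines a graph $\Gamma$ on $V(K)\times[m]$ with edges $(x,i)\to(y,\sigma_e(i))$. A triangle of $K$ is *closed* if the product of its permutations, in cyclic order, is the identity. It then lifts to $m$ disjoint triangles, which inherit its colour.

Fix the permutations on $o$ so that their product is an $m$-cycle. Then $o$ lifts to one cycle of length $3m$. Its vertices and edges are called *root* vertices and edges, and all other vertices are *free*. Choose the remaining permutations uniformly, subject to every triangle other than $o$ being closed. We show below that this is possible.

Number the lifts of each black triangle other than $o$ uniformly at random. A lifted edge over $e$ is named $(e,i)$, where $i$ is the number of its black triangle. Root edges are named in a fixed way. Let $\alpha_e(i)$ and $\beta_e(i)$ be the $[m]$-coordinates of the tail and head of $(e,i)$.

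Fix a band. At a vertex $x$ of $K$, order the black triangles cyclically so that the in-edge of each and the out-edge of the next share a white triangle. Start after a hidden black triangle and omit the hidden ones, obtaining a list $b_1,\dots,b_l$. For $j<l$, let $e$ be the in-edge of $b_j$ at $x$, let $e^+$ be the out-edge of $b_{j+1}$, and define the *transport*
$$\rho_e=\alpha_{e^+}^{-1}\beta_e.$$
Thus the head of $(e,i)$ is the tail of $(e^+,\rho_e(i))$. A visible white triangle has edges $e,e^+,e^{++}$, and it is closed exactly when
$$\rho_{e^{++}}\rho_{e^+}\rho_e=1.\tag{2}$$
Let $\Omega$ be the set of families $\rho$ satisfying (2) on every visible white triangle. It contains the identity family.

The numbered lift of a closed black triangle is specified by three arbitrary permutations, one at each vertex. Given the data at $x$ for one triangle in the list, taken to be $o$ if $x\in o$, the transports at $x$ correspond bijectively to the data for the others. Consequently, consider the assignments to visible edges that extend the one on $o$ and close all other visible triangles. Such assignments exist, and a uniform one, numbered at random, makes $\rho$ uniform on $\Omega$.

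We claim that each such assignment has $(2+o(1))(m!)^{8k^2}$ extensions that close all hidden triangles, uniformly in the assignment. Give the hidden edges independent uniform permutations. For each hidden triangle, with product $h$, substitute
$$\mathbf 1\{h=1\}=\frac1{m!}\sum_\chi\chi(1)\chi(h).$$
Expand $\chi(h)$ as a trace in a real orthogonal representation, with one summation index at each vertex of the triangle.

A hidden edge occurs in exactly two factors. By Schur orthogonality, averaging over it gives zero unless both triangles carry the same $\chi$ and the same index at each end of the edge. In that case it gives $1/\chi(1)$. By connectivity, all hidden triangles carry one character.

The $60k^2$ identifications among the $66k^2$ indices contain no cycle, because every vertex has a visible edge. So $6k^2$ indices remain, and the remaining matrix entries have modulus at most one. Apart from the common factor $(m!)^{-22k^2}$, the term for $\chi$ has modulus at most
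$$\chi(1)^{22k^2-30k^2+6k^2}\le1/\chi(1).$$

The trivial character contributes 1. So does the sign character. Indeed, the product of the signs over all triangles is 1, as every edge occurs twice, and each visible triangle has an even product because $m$ is odd. Fact C now proves the claim.

In particular the random cover exists, and for every band
$$\mathbb P(\rho\in\mathcal E)\le2|\mathcal E|/|\Omega|\qquad(\mathcal E\subseteq\Omega).\tag{3}$$

**Step 4: labelling.** Label the root cycle by vertices of $[n]$ along the Euler tour of $L^+$. Suppose a free vertex has two root neighbours. Then the three vertices lie over a white triangle. That triangle is closed, so the two neighbours are adjacent and have different labels.

Label the free vertices one at a time. The label of $\omega$ is uniform among those that

- have been used on fewer than $12k^2m/n$ free vertices;
- have not been used within distance two of $\omega$;
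- are not adjacent, in the current image graph, to the label of a neighbour of $\omega$.

Free vertices contribute at most $26k^3D$ to any degree, so the image has maximum degree at most $\Lambda$. At most $n/4+4k^2+2k\Lambda\le n/2$ labels are therefore excluded. Distinct edges of $\Gamma$ map to distinct edges of the complete graph. Given $\Gamma$,
$$\mathbb P(\text{$j$ specified free vertices receive specified labels})\le(2/n)^j.\tag{4}$$

Let $B_2$ be the image of the lifted black triangles, and put $B=B_1\cup B_2$. This is a packing edge-disjoint from $L$. The images of the lifted white triangles decompose $L\cup\partial B$.

We also need a codegree bound. A *$(u,v)$-pair* is a pair of edges $\omega_1\to\omega_2$ and $\omega_3\to\omega_4$ of $\Gamma$, with $\omega_1$ free, whose labels are $u,z,z,v$ for some $z$. The labels $u,z,v$ are necessarily distinct. Let $\mathcal G$ be the event that there are at most
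$$\Theta=k^4\Lambda^2/n$$
such pairs for every $u,v$.

Put $w(\omega,z)=2/n$ for free $\omega$. For a root vertex, let $w(\omega,z)$ indicate that its label is $z$. Then $\sum_\omega w(\omega,z)\le\Lambda$ and $\sum_zw(\omega,z)\le2$. Weight each potential pair, together with its $z$, by the product of $w$ over its vertices. Separating the cases $\omega_2\ne\omega_3$ and $\omega_2=\omega_3$, the total weight is
$$\mu\le4k^2\Lambda^2/n+4k^2\Lambda/n\le5k^2\Lambda^2/n.$$

Each edge belongs to at most one $(u,v)$-pair. More than $\Theta$ pairs would thus include $j=\lceil\Theta/(8k)\rceil$ vertex-disjoint ones. By (4), this has probability at most $\mu^j/j!\le n^{-3}$. Hence $\mathbb P(\mathcal G)\ge1/2$. The final law of $B_2$ is obtained by conditioning on $\mathcal G$.

**Step 5: proof of (b).** Call a root vertex *spoiled* if it lies in a white triangle that has an edge of $\partial B'$. There are at most $6|B'|$ spoiled vertices. Let $Z$ consist of these and of the root vertices whose two neighbours on the root cycle are both spoiled. Then $|Z|\le12|B'|$, and a root vertex outside $Z$ has at most one neighbour in $Z$.

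Form $B''$ by deleting from $B$ the triangles of $B'$ and the lifted black triangles that meet $Z$. At most $12k|B'|$ triangles are deleted. Pack $L\cup\partial B''$ with the white triangles that are still intact. At most $36k|B'|$ white triangles are broken, and each leaves at most two edges. This bounds $e(L')$.

We claim that each root vertex $\omega$ meets at most two edges of the leave. If $\omega\in Z$, only its two root edges can remain.

If $\omega\notin Z$, a broken white triangle at $\omega$ borders a black triangle at some $\omega'\in Z$. It must contain $\omega'$. Otherwise it would consist of the two free vertices of that black triangle and a third vertex with $a=1$, and so would contain no root vertex. Thus it is the white triangle on the root edge $\omega\omega'$, and there is at most one of these. This proves the claim.

Adding the contributions of root and free vertices gives
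$$\Delta(L')\le\Delta(L^+)+26k^3D\le\Delta(L)+27k^3D.$$

**Step 6: proof of (a).** Fix a set $T$ of $t\ge1$ triangles. We bound the probability, before conditioning, that $T\subseteq B_2$ and $\mathcal G$ holds.

For each triangle of $T$, choose the black triangle of $K$ below it and the correspondence between their vertices. There are at most $(6k^3)^t$ choices. Some band contains at most $t/g$ of the triangles. Fix that band and forget those triangles, so that $s\ge t-t/g$ remain. Choose their numbers, in at most $m^s$ ways.

*Mark* the $3s$ edges of these lifted triangles, and all root edges. A marked edge is now a fixed name $(e,i)$ with required labels at its tail and head. We may assume that these requirements obey the bounds $\Lambda$ and $\Theta$, since otherwise the event is empty.

*Links.* Take a vertex $\omega$ of $\Gamma$ over $x$. Each $b_j$ in the list at $x$ gives a *corner* at $\omega$, consisting of an in-edge and an out-edge. List the corners whose edges are marked in this order. For each two consecutive marked corners, draw a *link* from the in-edge of the first to the out-edge of the second.

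A link is found by following transports through the intervening unmarked corners. We call the edges of those corners its *interior edges*. Thus the set of links depends only on $\rho$.

If there are $\lambda$ links, the marked triangles contain exactly $3s-\lambda$ free vertices. By (4), they receive the required labels with probability at most
$$(2/n)^{3s-\lambda}.\tag{5}$$
The probability is zero unless, in each link, the required head label of the first edge equals the required tail label of the second. Call a possible link set with this property a *pattern*.

*Counting patterns.* Links form disjoint directed paths and cycles on the marked edges. Cycle lengths are multiples of three, and no link joins two root edges. In each path choose a non-root edge as its *leader*. Each cycle has a link at a free vertex, because a non-root edge has a free end. Take the first edge of such a link as the leader of the cycle.

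The leaders, the kinds of component and the lengths on either side of the leaders can be specified in $O(1)^s$ ways. Starting from its leader, a path with $l$ links can be specified in at most $\Lambda^l$ ways.

For a cycle with $l$ links, specify $l-3$ edges going backwards from the leader. The last two edges form a $(u,v)$-pair with $u$ and $v$ known. This gives at most $\Lambda^{l-3}\Theta$ choices. The number of patterns with $\lambda$ links and $\gamma$ cycles is therefore at most
$$O(1)^s\Lambda^{\lambda-3\gamma}\Theta^\gamma.\tag{6}$$

*The probability of a pattern.* Fix a pattern and its leaders, and let $\mathcal E\subseteq\Omega$ be the set of $\rho$ producing it. Its components contain $y=\lambda-\gamma$ edges other than leaders. Let $Y_e\subseteq[m]$ index those over $e$.

For $\rho\in\mathcal E$, let $F_e(\rho)$ index the leaders and interior edges over $e$. It is disjoint from $Y_e$. It has at most $4s$ elements, since a link passes over $e$ at most once.

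Choose injections $\iota_e:Y_e\to[m]\setminus F_e(\rho)$. Extend each to a permutation $\tau_e$ that fixes everything outside $Y_e\cup\iota_e(Y_e)$, by a rule depending only on $\iota_e$. Put
$$\rho'_e=\tau_{e^+}\rho_e\tau_e^{-1}.$$
This preserves (2), so $\rho'\in\Omega$.

The map $(\rho,\iota)\mapsto\rho'$ is injective. Consider a link from $(e,i)$ to $(e^*,i^*)$. The pattern determines which transports are composed along it. All its interior edges are fixed by $\tau$, so the same composition for $\rho'$ sends $\tau_e(i)$ to $\tau_{e^*}(i^*)$. Leaders are also fixed. Working outwards from them, we recover every $\iota_e$ from $\rho'$, and hence $\tau$ and $\rho$.

If $s\le m/14$, there are at least $(m/2)^y$ choices of $\iota$. Otherwise there are at least
$$\prod_e|Y_e|!\ \ge\ (m/k^3)^y\exp(-3m)\ \ge\ (m/k^3)^y\exp(-42s),$$
where we applied $j!\ge x^j\exp(-x)$ with $x=m/k^3$ on each of the $3k^3$ edges of $K$. In both cases (3) gives
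$$\mathbb P(\rho\in\mathcal E)\le O(1)^s(k^3/m)^{\lambda-\gamma}.\tag{7}$$

*Summation.* Multiply (5), (6), (7) and the $m^s$ choices of numbers. The result is at most
$$O(1)^s\Big(\frac m{n^3}\Big)^s\sum_{3\gamma\le\lambda\le3s}\Big(\frac{k^3\Lambda n}{m}\Big)^{\lambda-3\gamma}\Big(\frac{k^6\Theta n^3}{m^2}\Big)^\gamma.$$
The two ratios in the sum are at most $2k^8$ and $4k^{20}$. Replacing $(m/n^3)^s$ by $(m/n^3)^t$ costs a factor of at most $n^{3t/g}\le\exp(3t)$.

Including the initial $(6k^3)^t$ choices and the conditioning on $\mathcal G$, we find that $B_2$ is $k^{O(1)}m/n^3$-spread given $B_1$. Summing over the ways to divide a set between $B_1$ and $B_2$ proves (a). ∎

### S3. Proof of Theorem 4

We first add a tail bound to Fact A, using the coupling method of Marton (1986).

**Lemma 8.** *In the setting of Fact A, let $R\ge2$, $R\pi_0\le1$ and $s>0$. The probability that $|B\setminus X_{R\pi_0}|\ge s$ for every possible value of $B$ is at most $\exp(-Rs/16)$.*

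*Proof.* Let this probability be $a>0$, and let $Y$ be distributed as $X_{R\pi_0}$ conditioned on the event. Order $X$, and let $q_i$ be the conditional probability that $i\in Y$ given the earlier elements. Using independent uniform variables $U_i$, put $i\in Y$ when $U_i\le q_i$, and $i\in X_{\pi_0}$ when $U_i\le\pi_0$.

If $q_i<\pi_0$, the Bernoulli relative entropy satisfies
$$\mathrm{kl}(q_i,R\pi_0)\ge\frac{(R\pi_0-q_i)^2}{2R\pi_0}\ge\frac{R\pi_0}8.$$
Fact A and the chain rule for relative entropy now give
$$\frac s2\le\mathbb E|X_{\pi_0}\setminus Y|=\sum_i\mathbb E(\pi_0-q_i)_+\le\frac8R\log\frac1a.\qquad∎$$

*Proof of Theorem 4.* Let $X$ be the set of all triangles on $[n]$. Take $\kappa$ from Proposition 7 and $\pi_0$ from Fact A. Put $\pi=k^7\pi_0$ and $\theta=n\pi=k^{O(1)}D/n$. Then $n\theta^2\ge k^2$. For large $c_1$, we also have $D\le n/k^7$ and $\theta\le1$.

**A random packing.** Let $W=X_\pi$, and colour its members independently and uniformly from $[k]$. With high probability:

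- each pair of vertices lies in at most $k$ triangles of $W$;
- $\partial W$ has maximum degree at most $2n\theta$;
- $\partial W$ has codegrees at most $9n\theta^2$.

These follow from binomial tail bounds. For the last, expose the triangles containing $u$ but not $v$. Then count the triangles that contain $v$ but not $u$ and meet the exposed neighbourhood. Their mean number is at most $2n\theta^2$.

On this event, let each pair independently select at most one triangle of $W$ containing it, each with probability $1/k$. Let $P$ consist of the triangles selected by all three of their pairs. It is a packing. Write $P_j$ for its colour classes.

We compare it with independent sampling by the argument of McDiarmid (1980). Fix the coloured set $W$ and a family of packings. Change one pair's selection rule so that it selects its triangles independently, each with probability $1/k$.

Given all other selections, the event that $P_j$ contains a member of the family is either certain or a union of single selections by this pair. This is because a packing uses the pair at most once. Making those selections independent, rather than disjoint, cannot increase its probability. Once every pair has been changed, $P_j$ has the unconditional law of $X_{k^3\pi_0}$.

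For a nonempty admissible $L$, apply this comparison to the family of packings $B\setminus B'$, where $B$ is a possible value in Proposition 7 and $|B'|<e(L)/(144k)$. By Lemma 8, the probability that $W$ has the three properties but $P_j$ contains no member of this family is at most
$$\exp\{-k^2e(L)/2304\}\le n^{-3e(L)}.$$
There are at most $n^{2l}$ graphs with $l$ edges. Hence, with high probability, for every $j$ and every nonempty admissible $L$ some possible $B$ satisfies
$$|B\setminus P_j|<e(L)/(144k).\tag{8}$$
Condition on this and on the three properties of $W$.

**The graph $\partial P$ is a $D$-absorber.** Let $L_0$ be divisible and edge-disjoint from $\partial P$, with $\Delta(L_0)\le D$. Given a nonempty $L_{j-1}$, apply (8) and Proposition 7(b) with $B'=B\setminus P_j$. Together with the unused triangles of $P_j$, this packs $L_{j-1}\cup\partial P_j$ with a divisible leave $L_j$ satisfying
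$$e(L_j)\le e(L_{j-1})/2,\qquad\Delta(L_j)\le\Delta(L_{j-1})+27k^3D.$$
Since $D+27k^4D\le k^5D$, all these leaves are admissible. Since $2^k>Dn$, the leave is empty after at most $k$ rounds. The remaining colour classes complete the decomposition.

**The graph $\partial P$ is spread.** Let $S$ be a nonempty edge set. We may assume that it obeys the degree and codegree bounds for $\partial W$. Write $|\tau\cap S|$ for the number of edges of $S$ in a triangle $\tau$.

If $S\subseteq\partial P$, then $W$ contains a packing $T$ that covers $S$ and has $|\tau\cap S|\ge1$ for every $\tau\in T$. Before conditioning, this has probability at most
$$\sum_T\pi^{|T|}\le\theta^{|S|}\prod_{\tau:\,|\tau\cap S|\ge1}\big(1+\pi\theta^{-|\tau\cap S|}\big).$$
An edge of $S$ lies in at most $n$, $4n\theta$ and $9n\theta^2$ triangles having respectively one, two and three edges in $S$. As $\pi=\theta/n$, the product is at most $\exp(14|S|)$.

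We have constructed an $O(\theta)$-spread random $D$-absorber. Apply Lemma 8 on the set of all pairs, with $R=k$ and $s=1$. For large $c_1$, it shows that $G(n,p)$ contains a $D$-absorber with probability at least $1-\exp(-k/16)$. ∎

### S4. Proofs of Theorems 5 and 6

*Proof of Theorem 5.* Split the edges of $G$ at random into $G_1\sim G(n,\varepsilon p)$ and $G_0\sim G(n,(1-\varepsilon)p)$. Put $D=\varepsilon np/(\log n)^{c_1}$, which exceeds $n^{1/2}$ when $C$ is large. With high probability $G_1$ contains a $D$-absorber $A$, and Theorem 3 holds for $G_0$.

Take any divisible $H$ satisfying Assumption 2. The graph $H\setminus A$ contains $G_0$, and its codegrees are at most $(1+10^{-4})n(1-\varepsilon)^2p^2$. It therefore has a packing whose leave $L$ has maximum degree $O(np\,d^{-\eta})$. This is at most $D$ when $C$ is large. Since $H$ and $A$ are divisible, so is $L$. Thus $A\cup L$ has a triangle decomposition, which completes one of $H$. ∎

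*Proof of Theorem 6.* Part (ii) follows from Fact D and Theorem 5.

For (i), let $\varepsilon=10^{-5}$. Split $G$ at random into $G'\sim G(n,(1-\varepsilon/3)p)$ and $R\sim G(n,\varepsilon p/3)$. With high probability the codegrees of $G$ are $(1+o(1))np^2$. By Theorem 5, every divisible graph between $G'$ and $G$ then has a triangle decomposition.

Let $O$ be the set of odd-degree vertices of $G$. Given $R$, every other pair belongs to $G'$ independently, with a common probability in $[p/2,1/2]$. With high probability $\Delta(R)\le n/4$. In that case, for $1\le|S|\le n/2$,
$$\big|\mathbb E\{(-1)^{|O\cap S|}\mid R\}\big|\le\exp(-pn|S|/4),$$
because $|O\cap S|$ has the parity of the number of edges leaving $S$. These bounds sum to $o(1)$. By Fourier inversion, up to $o(1)$ in total variation, $O$ is a uniform set of even size independent of $R$.

So with high probability $|O|=(1/2+o(1))n$ and $R[O]$ has a perfect matching. The latter holds because its density is far above the threshold $\log|O|/|O|$ of Erdős & Rényi (1966).

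Fix one matching edge. Since $np^2\to\infty$, with high probability its ends are also joined in $R$ by paths of lengths two and three with interior vertices outside $O$. Keep the edge, or replace it by one of these paths, so that the resulting graph $F$ has $e(F)\equiv e(G)\pmod3$.

Then $G\setminus F$ is divisible and contains $G'$, so it has a triangle decomposition. Finally, $e(F)\le|O|/2+2$, while every leave has at least $|O|/2$ edges. This gives the stated formula. ∎
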